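\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.78]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
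\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{A Tsen--Lang bound over power series fields in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic. We prove that a form of degree $d$ over $k[[x_1,\dots,x_m]]$ has a nontrivial zero if, away from a curve in the base, its singular locus has codimension at least $((m+2)d+m)^m$. The exponent $m$ is optimal. In particular, every nonsingular form of degree $d$ in at least $(4d+2)^2$ variables over $k((x,y))$ has a nontrivial zero. We first construct, for an arbitrary form in sufficiently many variables, a nonzero vector that solves the equation to high order relative to the ideal generated by its own coordinates. We then lift this vector to a zero. In characteristic zero we also obtain the exact bound $n>d^m$ on a dense open set of forms. Whether $k((x_1,\dots,x_m))$ is a $C_m$ field is not decided here.
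\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A field is $C_i$ if every form of degree $d$ in $n>d^i$ variables over it is \emph{isotropic}, that is, has a nontrivial zero. Let $k$ be algebraically closed. By the theorem of Tsen and Lang, the field $k(x_1,\dots,x_m)$ is $C_m$ (\cite{Lang,Nagata}). The reason is a count: polynomial vectors of degree $b$ have about $nb^m/m!$ coefficients, on which the equation imposes about $(db)^m/m!$ conditions. By Greenberg's theorem, the iterated Laurent series field $k((x_1))\cdots((x_m))$ is $C_m$ as well (\cite{Greenberg}).

It is a long-standing question whether the same holds for the field lying between these two,
\[
K=k((x_1,\dots,x_m))=\mathrm{Frac}(R),\qquad R=k[[x_1,\dots,x_m]],\qquad m\geq 2.
\]
Counting coefficients still produces solutions modulo every power $\fm^N$ of the maximal ideal, but their order of vanishing may grow with $N$, so that they tend to the trivial solution. When $m=1$ one divides by a power of the uniformizer. When $m\geq 2$ the coordinates of a solution can vanish to high order and yet have no common factor.

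In this paper we overcome this difficulty under a hypothesis on the singular locus, of the kind used by Birch over number fields (\cite{Birch}). We obtain a bound with the expected exponent $m$, for every $m$ and in every characteristic. This falls short of the $C_m$ property in two ways: the hypothesis is a real restriction, and our bound exceeds $d^m$ by a factor bounded in terms of $m$. The results are as follows.\\

\noindent\textbf{The main theorem.} Let $f\in R[T_1,\dots,T_n]$ be a form of degree $d\geq 2$. Its \emph{singular locus} is the closed subset
\[
\Sigma(f)=\Big\{f=\frac{\partial f}{\partial T_1}=\dots=\frac{\partial f}{\partial T_n}=\frac{\partial f}{\partial x_1}=\dots=\frac{\partial f}{\partial x_m}=0\Big\}\subset \bA^n_R .
\]
It refers to the total space of the hypersurface, and is contained in the union of the singular loci of the fibres.

\begin{thmintro}\label{thmA}
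Assume that every irreducible component of $\Sigma(f)$ of codimension less than $((m+2)d+m)^m$ in $\bA^n_R$ lies over a closed subset of $\Spec R$ of dimension at most one. Then $f$ is isotropic over $K$.
\end{thmintro}

Nothing is required over the exceptional curve, and all coefficients of $f$ may vanish along it to any order. The bound does not depend on that curve or on the degeneration of $f$ there. When $m=2$ the hypothesis only concerns the generic fibre, so we get a statement with no condition on the reduction.

\begin{corintro}\label{corB}
Let $k$ be algebraically closed, of any characteristic. Every smooth hypersurface of degree $d\geq 2$ in $\bP^{n-1}$ over $k((x,y))$, with $n\geq (4d+2)^2$, has a rational point.
\end{corintro}

\noindent\textbf{Approximate zeros.} For $u\in R^n$, let $I(u)$ be the ideal generated by its coordinates, which we call the \emph{base ideal} of $u$. We measure the accuracy of $u$ by powers of $I(u)$. In Section \ref{sec:approx} we prove, with no hypothesis on singularities, that there is $u\neq 0$ with
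\[
f(u)\in \fh\, I(u)^D .
\]
Here $\fh$ is any ideal with $\dim R/\fh\leq 1$, and the number of variables needed does not depend on $\fh$ (Theorem \ref{thm:approx}).

The equations to be imposed now depend on the unknown. We therefore fix a candidate $I$ for the base ideal, compare the codimension of the corresponding space of solutions with the number of equations, and choose $I$ so as to optimize this comparison. Two modifications of $I$ are available. One removes a single element, by passing to a point on the exceptional fibre of the blow-up of $I$. It shows that an optimal $I$ is integral over the base ideal of a solution. The other replaces $I$ with $(I:x_1)$. It is a substitute for division by the uniformizer, and it bounds the order of an optimal $I$.\\

\noindent\textbf{Lifting.} In Section \ref{sec:lift} we use the hypothesis on $\Sigma(f)$ to compare $I(u)$ with the ideal generated by the partial derivatives of $f$ at $u$. The Brian\c{c}on--Skoda theorem and Tougeron's implicit function theorem then turn an approximate zero with $D=(m+1)d$ into a zero.\\

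\noindent\textbf{Optimality and general forms.} In Section \ref{sec:opt} we show that Theorem \ref{thmA} becomes false if its bound is replaced with $d^m$ (Proposition \ref{prop:example}). In the other direction, if $k$ has characteristic zero and $n>d^m$, then the isotropic forms contain a dense open set for the $\fm$-adic topology (Theorem \ref{thm:general}).\\

\noindent\textbf{Leftovers and future directions.}

\textsf{1) Larger exceptional loci.} Our argument uses that a hyperplane can cut the exceptional locus down to the closed point. To remove this restriction is as hard as the original question: a bound $Cd^{m+1}$ for all smooth hypersurfaces over the field in $m+1$ variables would imply that $k((x_1,\dots,x_m))$ is $C_m$ (Proposition \ref{prop:frontier}).

\textsf{2) The constant.} Most of the loss comes from the Brian\c{c}on--Skoda theorem. We do not know whether Theorem \ref{thmA} holds with the bound $d^m+1$.

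\textsf{3) Other residue fields.} We use dimension theory over $k$ throughout, and we have no analog for finite residue fields.\\

\noindent\textbf{Related works.} The closest results that we know concern quadratic or diagonal forms. Choi, Dai, Lam and Reznick used Weierstrass preparation to show that the $u$-invariant of $\mathbb C((x,y))$ is $4$ (\cite{CDLR}). Their method applies to diagonal forms of any degree. Combined with Brauer's diagonalization, it gives a finite bound in each degree over $\mathbb C((x,y))$, which is doubly exponential in $d$ in Wooley's version (\cite{Brauer,Wooley}). Quadratic forms over fields of power series are studied further in \cite{CTOP,Hu}, and the Kato--Kuzumaki variants of the $C_i$ property over $\mathbb C((x,y))$ in \cite{Izquierdo}. We know of no earlier polynomial bound for the forms of Theorem \ref{thmA} when $m\geq 3$, nor for those of Corollary \ref{corB} in positive characteristic. Over global function fields, a Birch theorem with polynomially many variables was obtained recently, by different methods, in \cite{HaseLiu}.

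Several ingredients of the proof are classical. The plan of counting modulo $\fm^N$ and then applying a strong approximation theorem is Greenberg's (\cite{Greenberg}). Watanabe observed that the integrally closed ideals of colength one in a given integrally closed ideal form a variety of dimension $m-1$ (\cite{Watanabe}); a family of this kind is used in Lemma \ref{lem:shrink}. The estimate on the number of generators in Lemma \ref{lem:colength} is a weak form of a known one (see \cite{BI}), and the last step of Lemma \ref{lem:lift} is due to Tougeron (\cite{Tougeron}).\\

\noindent\textbf{Notations.} Throughout, $k$ is algebraically closed, $m\geq 2$, $R=k[[x_1,\dots,x_m]]$, $\fm$ is its maximal ideal and $K$ its fraction field. We write $\ell$ for the length of an $R$-module. An ideal $I$ is \emph{cofinite} if $\ell(R/I)<\infty$; the unit ideal is allowed. The integral closure of $I$ is $\overline I$, and $IR^n$ is the set of vectors with coordinates in $I$. A form of degree $d$ may be the zero polynomial.

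\section{Cofinite ideals and cones}

This section collects the commutative algebra and the dimension estimates used in the rest of the paper.

\subsection{Recollection on integral closure and approximation}\label{recoll}
We will use the following four results.

\begin{enumerate}
\item[(R1)] (\emph{Valuative criterion}, \cite[Ch.~6]{HS}.) An element $a\in R$ lies in $\overline I$ if and only if $v(a)\geq v(I)$ for every valuation $v$ of $K$ that is nonnegative on $R$ and positive on $\fm$. In particular, the powers of $\fm$ are integrally closed.

\item[(R2)] (\emph{Reductions}, \cite{NR}, \cite[Ch.~1 and 8]{HS}.) Let $I\neq 0$ be an ideal, and put $Y_I=\Proj \bigoplus_{j\geq 0}I^j/\fm I^j$. This is a projective $k$-scheme of dimension at most $m-1$. For $u_1,\dots,u_n\in I$, one has $I\subset\overline{(u_1,\dots,u_n)}$ if and only if the classes of the $u_i$ in $I/\fm I$ have no common zero on $Y_I$.

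\item[(R3)] (\emph{Brian\c{c}on--Skoda theorem}, \cite{LS}, \cite[Ch.~13]{HS}.) For every ideal $I$ of $R$ and every $j\geq 1$, one has $\overline{I^{j+m-1}}\subset I^j$.

\item[(R4)] (\emph{Strong approximation}, \cite{PP}; see also \cite{Rond}.) Let $F\in R[Z_1,\dots,Z_q]$ and $M\geq 1$. There is an integer $N$ such that every $z\in R^q$ with $F(z)\in\fm^N$ is congruent modulo $\fm^M$ to some $z'\in R^q$ with $F(z')=0$.
\end{enumerate}

\subsection{Colengths}

\begin{lem}\label{lem:colength}
Let $A=k[[x_1,\dots,x_r]]$, with $r\geq 1$ and maximal ideal $\mathfrak n$. Let $s\geq 0$ and $E\geq 1$ be integers, and let $\varepsilon>0$. There is a constant $C$ such that, for every cofinite ideal $I\subset A$,
\[
\ell(A/\mathfrak n^sI^E)\leq (E^r+\varepsilon)\,\ell(A/I)+C .
\]
\end{lem}

\begin{proof}
Order the monomials by degree, and lexicographically within each degree. Let $\ini(a)$ be the smallest monomial of a nonzero series $a$. Passing to initial ideals preserves colengths, and $\ini(\mathfrak n^sI^E)\supset \mathfrak n^s\ini(I)^E$. We may thus assume that $I$ is a monomial ideal. Let $x^\alpha$, $\alpha\in G$, be its minimal monomial generators.

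Let $H\subset I^E$ be generated by the $x^{E\alpha}$, $\alpha\in G$. A monomial $x^\beta$ lies in $H$ if and only if $x^{\lfloor\beta/E\rfloor}\in I$, so $\ell(A/H)=E^r\ell(A/I)$. Therefore
\[
\ell(A/\mathfrak n^sI^E)\leq \ell(A/\mathfrak n^sH)\leq E^r\ell(A/I)+|G|\,\ell(A/\mathfrak n^s).
\]
Fix an integer $L\geq 1$. At most $L^r$ elements of $G$ have all their entries less than $L$. If $\alpha\in G$ has $\alpha_j\geq L$, then the $L$ monomials $x^\alpha/x_j^i$, $1\leq i\leq L$, lie outside $I$. For fixed $j$ these sets of monomials are pairwise disjoint, because two minimal generators cannot differ in the exponent of $x_j$ alone. Hence $|G|\leq L^r+r\,\ell(A/I)/L$, and it suffices to take $L$ large.
\end{proof}

\begin{defin}
For a cofinite ideal $I\subset R$, we put $o(I)=\ell\big(R/(I+(x_1))\big)$.
\end{defin}

Since $m\geq 2$, an inclusion $I\subset\fm^j$ implies $o(I)\geq j$.

\begin{lem}\label{lem:colon}
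For $I$ cofinite and $j\geq 1$, we have $\ell\big((I:x_1^j)/I\big)\leq j\,o(I)$, with equality for $j=1$.
\end{lem}

\begin{proof}
The kernel and the cokernel of multiplication by $x_1^j$ on $R/I$ have the same length. The cokernel has a filtration by $j$ quotients of $R/(I+(x_1))$.
\end{proof}

\subsection{Cones}

\begin{defin}
A \emph{cone} is a subset $W\subset R^n$ defined by finitely many homogeneous polynomial equations of positive degree in finitely many Taylor coefficients. For large $r$, it is the inverse image of an algebraic subset of the $k$-vector space $(R/\fm^r)^n$. We denote by $\codim W$ the codimension of this subset, which does not depend on $r$.
\end{defin}

For instance, $IR^n$ is a cone of codimension $n\,\ell(R/I)$ when $I$ is cofinite. Every irreducible component of a cone contains $0$. By the affine dimension theorem, adding $c$ homogeneous equations of positive degree therefore raises the codimension by at most $c$.

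\begin{lem}\label{lem:cut}
Let $f$ be a form of positive degree over $R$, and let $J'\subset J$ be cofinite ideals. If $W$ is a cone with $f(W)\subset J$, then
\[
\codim\{u\in W : f(u)\in J'\}\leq \codim W+\ell(J/J').
\]
\end{lem}

\begin{proof}
Choose $\ell(J/J')$ linear forms $\lambda$ on $R/J'$ whose restrictions to $J/J'$ are linearly independent. The subset in question is cut out in $W$ by the homogeneous equations $\lambda(f(u))=0$.
\end{proof}

The next two lemmas describe the two modifications of an ideal announced in the Introduction.

\begin{lem}\label{lem:shrink}
Let $I$ be a cofinite ideal and $W\subset IR^n$ a cone. Assume that no $u\in W$ satisfies $I\subset\overline{I(u)}$. Then there is an ideal $I'\subset I$ such that
\[
\ell(I/I')=1\qquad\text{and}\qquad \codim(W\cap I'R^n)\leq\codim W+m-1 .
\]
\end{lem}

\begin{proof}
For a closed point $p\in Y_I$, let $I_p$ be the set of elements of $I$ whose class in $I/\fm I$ vanishes at $p$. It is a $k$-hyperplane of $I$ containing $\fm I$, hence an ideal of colength one in $I$.

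Choose $r$ such that $\fm^r\subset\fm I$ and $W$ is defined modulo $\fm^r$, and regard $W$ as an algebraic subset of $(I/\fm^r)^n$. Consider the closed subset
\[
\Gamma=\{(u,p)\in W\times Y_I : u\in I_pR^n\}.
\]
By (R2) and the assumption, $\Gamma\to W$ is surjective, so $\dim\Gamma\geq\dim W$. Since $\dim Y_I\leq m-1$, the fibre of $\Gamma$ over some closed point $p$ has dimension at least $\dim W-(m-1)$. Take $I'=I_p$.
\end{proof}

\begin{lem}\label{lem:divide}
Let $I$ be a cofinite ideal and $W\subset IR^n$ a cone. Then $W'=\{u\in R^n : x_1u\in W\}$ is a cone contained in $(I:x_1)R^n$, and
\[
\codim W'\leq\codim W-n\,o(I).
\]
\end{lem}

\begin{proof}
Put $I'=(I:x_1)$. Choose $r$ such that $\fm^r\subset I$ and $W$ is defined modulo $\fm^r$. Then $W'$ is the inverse image of $W$ under the linear map
\[
\varphi\colon (I'/\fm^r)^n\longrightarrow (I/\fm^r)^n,\qquad u\longmapsto x_1u .
\]
The codimension of $W$ in the target is $c=\codim W-n\,\ell(R/I)$. As every component of $W$ contains $0$, the intersection $W\cap\mathrm{im}\,\varphi$ has codimension at most $c$ in $\mathrm{im}\,\varphi$. So $W'$ has codimension at most $c$ in the source of $\varphi$. This gives $\codim W'\leq c+n\,\ell(R/I')$. Finally, $\ell(R/I)-\ell(R/I')=o(I)$ by Lemma \ref{lem:colon}.
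\end{proof}

\begin{rem}
Lemma \ref{lem:divide} does not ask the elements of $W$ to be divisible by $x_1$. This is what makes it usable when $m\geq 2$.
\end{rem}

\section{Approximate zeros}\label{sec:approx}

\subsection{Statement and setup}\label{setup}
In this section we prove the following result, in which $f$ may have arbitrary singularities.

\begin{thm}\label{thm:approx}
Let $f\in R[T_1,\dots,T_n]$ be a form of degree $d\geq 1$, and let $\fh\subset\fm$ be an ideal with $\dim R/\fh\leq 1$. Let $D\geq 1$, put $E=D+m-1$, and assume that
\begin{equation}\label{eq:n}
n\geq (d+E)E^{m-1}+m .
\end{equation}
Then there is a nonzero $u\in R^n$ such that $f(u)\in\fh\,I(u)^D$.
\end{thm}

We keep these hypotheses until the end of the section. Only finitely many primes other than $\fm$ contain $\fh$, and none of them contains all the $x_j$. As $k$ is infinite, a linear change of coordinates allows us to assume that none of them contains $x_1$. Then $\fh+(x_1)$ is cofinite.

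\begin{defin}
For an integer $N\geq 1$ and a cofinite ideal $I$, we put
\begin{align*}
J_N(I)&=\fh I^E+(x_1^N),\\
W_N(I)&=\{u\in IR^n : f(u)\in J_N(I)\},\\
\Phi_N(I)&=\codim W_N(I)-\ell(R/J_N(I))-(m-1)\,\ell(R/I)\ \in\mathbb Z .
\end{align*}
We call $I$ \emph{$N$-optimal} if it minimizes $\Phi_N$ among all cofinite ideals, and has the largest colength among the ideals that do so.
\end{defin}

The ideal $J_N(I)$ contains $(\fh+(x_1^N))I^E$. It is therefore cofinite, and $W_N(I)$ is a cone. Note that $J_N$ preserves inclusions.

\subsection{Optimal ideals}

\begin{lem}\label{lem:exists}
For every $N$, there is an $N$-optimal ideal.
\end{lem}

\begin{proof}
Choose $s$ with $\fm^s\subset\fh+(x_1^N)$, so that $J_N(I)\supset\fm^sI^E$. By Lemma \ref{lem:colength}, there is a constant $C_N$ such that $\ell(R/J_N(I))\leq (E^m+\frac12)\ell(R/I)+C_N$ for all $I$. On the other hand, $\codim W_N(I)\geq n\,\ell(R/I)$, and $n\geq E^m+m$ by \eqref{eq:n}. Hence
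\[
\Phi_N(I)\geq\tfrac12\,\ell(R/I)-C_N .
\]
So the integer-valued function $\Phi_N$ attains its minimum, and its minimizers have bounded colength.
\end{proof}

\begin{prop}\label{prop:reduction}
If $I$ is $N$-optimal, there is $u\in W_N(I)$ such that $I\subset\overline{I(u)}$.
\end{prop}

\begin{proof}
Assume the contrary. Lemma \ref{lem:shrink}, applied to $W_N(I)$, gives an ideal $I'\subset I$ of colength one in $I$. The cone $W_N(I')$ consists of those $u\in W_N(I)\cap I'R^n$ with $f(u)\in J_N(I')$. By Lemma \ref{lem:cut},
\[
\codim W_N(I')\leq\codim W_N(I)+(m-1)+\ell\big(J_N(I)/J_N(I')\big).
\]
This says that $\Phi_N(I')\leq\Phi_N(I)$. Thus $I'$ is a minimizer of larger colength than $I$, a contradiction.
\end{proof}

The colength of an optimal ideal may grow with $N$, but its order does not.

\begin{prop}\label{prop:order}
There is an integer $M$, independent of $N$, such that no $N$-optimal ideal is contained in $\fm^M$.
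\end{prop}

\begin{proof}
Let $I$ be $N$-optimal. Put $I'=(I:x_1)$, $J=J_N(I)$ and $J'=J_N(I')$. From $x_1I'\subset I\subset I'$ we get
\[
J\subset J'\subset (J:x_1^E).
\]
In particular $o(J')\leq o(J)$, and Lemma \ref{lem:colon} gives
\begin{equation}\label{eq:lengths}
\ell(I'/I)=o(I),\qquad \ell(J'/J)\leq E\,o(J),\qquad \ell\big((J':x_1^d)/J'\big)\leq d\,o(J).
\end{equation}

Let $W'=\{u : x_1u\in W_N(I)\}\subset I'R^n$. For $u\in W'$ we have $x_1^df(u)=f(x_1u)\in J\subset J'$. Thus $f(W')\subset(J':x_1^d)$, and the $u\in W'$ with $f(u)\in J'$ lie in $W_N(I')$. Lemmas \ref{lem:cut} and \ref{lem:divide} yield
\[
\codim W_N(I')\leq\codim W'+d\,o(J)\leq\codim W_N(I)-n\,o(I)+d\,o(J).
\]
Together with \eqref{eq:lengths} and the minimality of $\Phi_N(I)$, this gives
\begin{equation}\label{eq:key}
0\leq\Phi_N(I')-\Phi_N(I)\leq-(n-m+1)\,o(I)+(d+E)\,o(J).
\end{equation}

It remains to estimate $o(J)$. Let $A=R/(x_1)$, a power series ring in $m-1$ variables. Since $N\geq 1$, we have $JA=(\fh A)(IA)^E$. The ideal $\fh A$ is cofinite and does not depend on $N$, while $IA$ has colength $o(I)$. Apply Lemma \ref{lem:colength} to $A$, with $\varepsilon=1/(2(d+E))$. We obtain a constant $C$, independent of $N$ and $I$, such that
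\[
(d+E)\,o(J)\leq\big((d+E)E^{m-1}+\tfrac12\big)\,o(I)+C .
\]
By \eqref{eq:n} we have $n-m+1\geq(d+E)E^{m-1}+1$, so \eqref{eq:key} implies $o(I)\leq 2C$. Any positive integer $M>2C$ has the required property.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $M$ be as in Proposition \ref{prop:order}. For each $N$, choose an $N$-optimal ideal $I$ and a vector $u\in W_N(I)$ with $I\subset\overline{I(u)}$ (Lemma \ref{lem:exists} and Proposition \ref{prop:reduction}). Since $\fm^M$ is integrally closed and does not contain $I$, we have $u\notin\fm^MR^n$. By (R3),
\[
I^E\subset\overline{I(u)^{D+m-1}}\subset I(u)^D,
\qquad\text{hence}\qquad f(u)\in\fh\,I(u)^D+\fm^N .
\]
Let $h_1,\dots,h_q$ generate $\fh$, and consider the polynomial equation
\[
f(T)-\sum_{i=1}^q\ \sum_{|\nu|=D}h_i\,Z_{i,\nu}\,T^\nu=0
\]
in the unknowns $T$ and $Z_{i,\nu}$. We have shown that, for every $N$, it has a solution modulo $\fm^N$ with $T\notin\fm^MR^n$. By (R4) it has an exact solution with $T\notin\fm^MR^n$.
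\end{proof}

\section{From approximate zeros to zeros}\label{sec:lift}

Here we prove Theorem \ref{thmA}. Throughout the section, $f\in R[T_1,\dots,T_n]$ is a form of degree $d\geq 2$.

\subsection{The singular locus}

\begin{defin}
For $u\in R^n$, we define two ideals of $R$:
\[
\fd(u)=\Big(\frac{\partial f}{\partial T_1}(u),\dots,\frac{\partial f}{\partial T_n}(u)\Big),\qquad
\fg(u)=\fd(u)+\Big(f(u),\frac{\partial f}{\partial x_1}(u),\dots,\frac{\partial f}{\partial x_m}(u)\Big).
\]
The form $\partial f/\partial x_j$ is obtained by differentiating the coefficients of $f$.
\end{defin}

\begin{lem}\label{lem:subspace}
Let $B\subset\Spec R$ be a nonempty proper closed subset, with complement $U$, and let $n'\geq 1$. Assume that $\Sigma(f)\cap\bA^n_U$ has codimension at least $n'+m-1$ in $\bA^n_U$. Then there are a linear subspace $P\subset k^n$ of dimension $n'$ and an ideal $\fc$ with zero locus $B$ such that
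\[
\fc\,I(u)^d\subset\overline{\fg(u)}\qquad\text{for all }u\in P\otimes_kR .
\]
\end{lem}

\begin{proof}
As $d\geq 2$, the set $\Sigma(f)$ contains the zero section, so $n'\leq n$. The equations of $\Sigma(f)$ are forms of degree $d$ or $d-1$, and they define a closed subset $Z\subset\bP^{n-1}_U$. Since $\dim U\leq m-1$, we have
\[
\dim Z\leq(m-1)+(n-1)-(n'+m-1)=n-n'-1 .
\]
The linear forms over $k$ that vanish on a given irreducible component of $Z$ form a proper subspace. Since $k$ is infinite, some hyperplane defined over $k$ contains no component of $Z$. Intersecting with it lowers the dimension, unless $Z$ is already empty. After $n-n'$ such steps we obtain a subspace $P$ of dimension $n'$ whose projectivization over $U$ does not meet $Z$.

We may assume that $P$ is given by $T_i=0$ for $i>n'$. Fix $i\leq n'$. Restrict the equations of $\Sigma(f)$ to $P$ and dehomogenize them with respect to $T_i$. The ideal that they generate in $R[T_1/T_i,\dots,T_{n'}/T_i]$ has its zero locus over $B$. It therefore contains a power $\fc$ of the ideal of $B$, which we may take independent of $i$.

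Let $u\in P\otimes_kR$ be nonzero, and let $v$ be a valuation as in (R1), with valuation ring $\mathcal O$. Choose $i$ with $v(u_i)=v(I(u))$. Substituting $u_j/u_i\in\mathcal O$ for $T_j/T_i$ and multiplying by $u_i^d$, we find $\fc\,u_i^d\subset\fg(u)\mathcal O$. We conclude by (R1).
\end{proof}

\subsection{The lifting lemma}

\begin{lem}\label{lem:lift}
Let $u\in R^n$, and let $\fa$ be a nonzero ideal such that
\[
\fa\subset\overline{\fg(u)}\qquad\text{and}\qquad f(u)\in\fm^2\fa^{m+1}.
\]
Then there is $u'\in R^n$ with $f(u')=0$ and $I(u')=I(u)$.
\end{lem}

\begin{proof}
Write $\fd=\fd(u)$ and $g_i=\frac{\partial f}{\partial T_i}(u)$. The series $f(u)$ lies in $(\fm\fa)^2$, so it and its first partial derivatives lie in $\fm\fa$. The chain rule
\[
\frac{\partial}{\partial x_j}\big(f(u)\big)=\frac{\partial f}{\partial x_j}(u)+\sum_ig_i\frac{\partial u_i}{\partial x_j}
\]
then shows that $\fg(u)\subset\fd+\fm\fa$. For every valuation $v$ as in (R1), it follows that
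\[
v(\fa)\geq v(\fg(u))\geq\min\big(v(\fd),\,v(\fm)+v(\fa)\big).
\]
Since $v(\fm)>0$ and $\fa\neq 0$, this forces $v(\fa)\geq v(\fd)$. Thus $\fa\subset\overline\fd$. By (R3) we get $\fa^{m+1}\subset\overline{\fd^{m+1}}\subset\fd^2$, so we can write
\[
f(u)=\sum_{i,j}g_ig_j\,e_{ij},\qquad e_{ij}\in\fm .
\]

We look for $u'$ of the form $u'_i=u_i+\sum_jg_jz_{ij}$. Expanding the polynomial $f$ around $u$ gives
\[
f(u')=\sum_{i,j}g_ig_j\big(e_{ij}+z_{ij}+Q_{ij}(z)\big),
\]
where the $Q_{ij}\in R[z]$ have no terms of degree less than two. By Hensel's lemma, the system $e_{ij}+z_{ij}+Q_{ij}(z)=0$ has a solution with all $z_{ij}\in\fm$. Then $f(u')=0$ and $u'\equiv u$ modulo $\fm\fd$. Since $d\geq 2$ we have $\fd\subset I(u)$, and Nakayama's lemma gives $I(u')=I(u)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put
\[
D=(m+1)d,\qquad E=D+m-1,\qquad n'=(d+E)E^{m-1}+m,\qquad Q=(m+2)d+m .
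\]
Then $Q=d+E+1$ and $Q^{m-1}\geq Q\geq 2m-1$, so that
\[
n'+m-1\leq(Q-1)Q^{m-1}+2m-1\leq Q^m .
\]
By hypothesis, there is a closed subset $B\subset\Spec R$ of dimension at most one, containing the closed point, over whose complement $\Sigma(f)$ has codimension at least $Q^m$. Let $P$ and $\fc$ be given by Lemma \ref{lem:subspace}. The ideal $\fh=\fm^2\fc^{m+1}$ has zero locus $B$, so $\dim R/\fh\leq 1$.

Apply Theorem \ref{thm:approx} to the restriction of $f$ to $P\otimes_kR\simeq R^{n'}$. We obtain a nonzero $u\in P\otimes_kR$ with
\[
f(u)\in\fh\,I(u)^{D}=\fm^2\fa^{m+1},\qquad\text{where }\fa=\fc\,I(u)^d .
\]
The ideal $\fa$ is nonzero, and it is contained in $\overline{\fg(u)}$ by the choice of $P$ and $\fc$. Lemma \ref{lem:lift}, applied to $f$ in all $n$ variables, provides a zero $u'$ with $I(u')=I(u)\neq 0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
After clearing denominators, the hypersurface is defined by a form $f$ over $R=k[[x,y]]$. By smoothness, the generic fibre of $\Sigma(f)$ is the origin. Hence the only component of $\Sigma(f)$ dominating $\Spec R$ is the zero section, which has codimension $n\geq(4d+2)^2$. The other components lie over proper closed subsets of $\Spec R$, and these have dimension at most one. So Theorem \ref{thmA} applies.
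\end{proof}

\begin{rem}
The hypothesis of Theorem \ref{thmA} can be checked on fibres. It holds if, for every prime $\mathfrak p\subset R$ of height at most $m-2$, the common zeros of $f$ and the $\partial f/\partial T_i$ have codimension at least $((m+2)d+m)^m$ in $\bA^n_{\kappa(\mathfrak p)}$. Indeed, the codimension of a point of $\bA^n_R$ is at least its codimension in its fibre.
\end{rem}

\section{Optimality and general forms}\label{sec:opt}

We end by comparing Theorem \ref{thmA} with the $C_m$ property.

\subsection{The exponent cannot be lowered}

\begin{prop}\label{prop:example}
For every $d\geq 2$ there is an anisotropic form $f$ of degree $d$ in $n=d^m$ variables over $R$ such that, away from the closed point of $\Spec R$, the set $\Sigma(f)$ is the zero section.
\end{prop}

\begin{proof}
We perturb the classical example $f_0=\sum_\gamma x^\gamma T_\gamma^d$, where $\gamma$ runs over $\{0,\dots,d-1\}^m$. Let $u\in R^n$ be nonzero, and put $e=\min_\gamma\ord(u_\gamma)$. The nonzero terms $x^\gamma u_\gamma^d$ have distinct initial monomials, because the exponents differ modulo $d$. Hence $\ord f_0(u)\leq m(d-1)+de$. It follows that every form congruent to $f_0$ modulo $\fm^N$, with $N=m(d-1)+1$, is anisotropic.

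Consider the linear system spanned by $f_0$ and the monomials $x^\alpha T^\nu$ with $|\alpha|\in\{N,N+1\}$ and $|\nu|=d$. It defines an immersion of $(\bA^m_k\smallsetminus\{0\})\times\bP^{n-1}_k$ into a projective space. By Bertini's theorem, a general member $f$ is smooth, and we may normalize it so that the coefficient of $f_0$ is $1$. This form has both required properties.
\end{proof}

\subsection{Smooth hypersurfaces with arbitrary reduction}
The following observation, based on Lang's substitution argument (\cite{Lang}), explains why we could not extend Corollary \ref{corB} to more variables.

\begin{prop}\label{prop:frontier}
Suppose that there is a constant $C$ such that every smooth hypersurface of degree $d$ in $\bP^{n-1}$ over $k((x_1,\dots,x_m,t))$, with $n>Cd^{m+1}$, has a rational point. Then $K=k((x_1,\dots,x_m))$ is $C_m$.
\end{prop}

\begin{proof}
Let $f$ be an anisotropic form over $K$ with $n>d^m$; necessarily $d\geq 2$. The form $f(f(T^{(1)}),\dots,f(T^{(n)}))$ is anisotropic of degree $d^2$ in $n^2$ variables. By iterating this construction, we may assume that $n>Cd^m$.

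Let $G$ be a form of degree $d$ over $k$, in the $nd$ variables $T^{(0)},\dots,T^{(d-1)}$, that defines a smooth hypersurface. Put
\[
F=\sum_{j=0}^{d-1}t^jf(T^{(j)})+t^dG .
\]
The form $t^{-d}F$ specializes to $G$ at $t=\infty$, so $F$ defines a smooth hypersurface over $K(t)$. If $u$ is a primitive vector over $K[[t]]$, the nonzero terms $t^jf(u^{(j)})$ have distinct $t$-adic valuations, and the least of these is smaller than $d$. So $F$ is anisotropic over $K((t))$, and therefore over its subfield $k((x_1,\dots,x_m,t))$. As $nd>Cd^{m+1}$, this is a contradiction.
\end{proof}

\subsection{The exact bound for general forms}

\begin{thm}\label{thm:general}
Assume that $k$ has characteristic zero and that $n>d^m$. Then the isotropic forms of degree $d$ in $n$ variables over $R$ contain a subset that is open and dense for the $\fm$-adic topology.
\end{thm}

\begin{proof}
Let $f_0$ be a form with coefficients in $k[x]=k[x_1,\dots,x_m]$, and let $N\geq 1$. It is enough to find a nonempty open set of isotropic forms that are congruent to $f_0$ modulo $\fm^N$.

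Let $\mu_1,\dots,\mu_q$ be the monomials $x^\alpha T^\nu$ with $|\alpha|=N$ and $|\nu|=d$. Let $L$ be an algebraic closure of $k(t_1,\dots,t_q)$. By the Tsen--Lang theorem, $f_0+\sum t_a\mu_a$ has a nontrivial zero $w\in L[x]^n$. Let $w_e\neq 0$ be the homogeneous part of $w$ of lowest degree $e$. Since the characteristic is zero, there is an \'etale $k[t]$-algebra $A\subset L$ that contains all the coefficients of $w$, and in which one coefficient of $w_e$ is invertible. The image $\Omega$ of $\Spec A$ in $\bA^q_k$ is open and nonempty.

Let $\tau\in R^q$ satisfy $\tau(0)\in\Omega$. By Hensel's lemma, the homomorphism $k[t]\to R$ sending $t$ to $\tau$ extends to $A$. Extend it further to $\rho\colon A[x]\to R$ by sending $x_j$ to $x_j$. Then $\rho(w)$ is a zero of $f_0+\sum\tau_a\mu_a$. Modulo $\fm^{e+1}$, the vector $\rho(w)$ is the specialization of $w_e$ at a $k$-point of $\Spec A$, so it is nonzero. Thus, for $c\in\Omega(k)$, every form congruent to $f_0+\sum c_a\mu_a$ modulo $\fm^{N+1}$ is isotropic.
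\end{proof}

\end{document}
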